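# The Navier–Stokes equations with transport noise and no-slip boundary conditions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Navier–Stokes equations with Stratonovich transport noise of arbitrary size, on a smooth bounded domain in $\mathbb R^d$ with the no-slip condition, are locally well posed in the critical space $L^d$. The solutions obey Serrin's blow-up criterion and, for smooth noise, are smooth in the interior. We also prove stochastic maximal $L^p$-regularity for the corresponding Stokes system. Finally, we show that strong solutions in the usual class $L^2_tH^2_x$ do not exist in general. For a single compactly supported noise field and generic data, $D^2u$ is $p$-integrable against $\operatorname{dist}(x,\partial\mathcal O)^\beta$ exactly when $\beta>p-1$, that is, beyond the Muckenhoupt range. The main tool is a transform that eliminates the pressure exactly and preserves the Dirichlet condition.

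## 1. Introduction

### 1.1 The problem

Let $\mathcal O\subset\mathbb R^d$, $d\ge2$, be a bounded connected open set with $C^\infty$ boundary $\Gamma$. Write $\delta=\operatorname{dist}(\cdot,\Gamma)$ and, near $\Gamma$, $\mathbf n=\nabla\delta$. Let $P$ be the Helmholtz projection. The closures of the solenoidal test fields $C^\infty_{c,\sigma}$ in $L^p$ and in $H^1$ are denoted by $L^p_\sigma$ and $V$.

Let $(W^n)$ be independent Brownian motions for a filtration $(\mathscr F_t)$ satisfying the usual conditions. Processes are progressively measurable, initial values are $\mathscr F_0$-measurable, and repeated spatial indices are summed. We study

$$du=P[\mathcal Au-\operatorname{div}(u\otimes u)]\,dt+\sum_nPB_nu\,dW^n,\qquad u|_\Gamma=0,\quad u(0)=u_0,\tag{NS}$$

where

$$B_nu=b_n\cdot\nabla u+c_nu,\qquad \mathcal A=\nu\Delta+\frac\vartheta2\sum_nB_nPB_n,\qquad \nu>0,\quad\vartheta\in\{0,1\}.$$

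For $\vartheta=1$ this is the Itô form of the Stratonovich equation, and for $\vartheta=0$ it is the Itô model. Pure transport noise is the case $c_n=0$. Stochastic Lie transport is the case $c_nu=u^j\nabla b_n^j$. The associated linear problem is

$$du=P[\mathcal Au+f]\,dt+\sum_nP[B_nu+g_n]\,dW^n,\qquad u|_\Gamma=0.\tag{S}$$

In both equations $u$ is solenoidal, and the equation is tested against $C^\infty_{c,\sigma}$.

The vector fields $b_n(x)$ and matrices $c_n(x)$ satisfy condition $(H_k)$ if

$$\operatorname{div}b_n=0,\qquad\sum_n\big(\|b_n\|^2_{C^{k+1}(\overline{\mathcal O})}+\|c_n\|^2_{C^{k+1}(\overline{\mathcal O})}\big)<\infty .$$

**Throughout we assume** $(H_0)$ and parabolicity: for some $\nu_0>0$,

$$\hat a:=a-\tfrac12\sum_nb_n\otimes b_n\ge\nu_0I,\qquad\text{where }a:=\nu I+\tfrac\vartheta2\sum_nb_n\otimes b_n .$$

Parabolicity is automatic when $\vartheta=1$. No boundary condition is imposed on $b_n$ or $c_n$.

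### 1.2 Previous results

Without a boundary, local well-posedness is due to Mikulevicius and Rozovskii [MR], and in critical spaces to Agresti and Veraar [AV1]. For Navier-slip conditions see Goodair [G1] and Zhao [Z].

For the no-slip condition, the $L^2$ theory gives weak solutions, which are unique if $d=2$; see [FG, G3]. Strong solutions are known when the projected noise preserves the boundary condition [GZ]. Transport noise does not, because $P$ destroys zero traces [G2]. Goodair [G3] records that the existence of local strong solutions for $d=3$, and of global ones for $d=2$, is unknown. Agresti and Veraar include the no-slip case among the open problems of their survey [AV2]. They identify stochastic maximal $L^p$-regularity for (S) as the missing ingredient, and note that small noise can be handled by perturbation.

For scalar Dirichlet problems, the obstruction to boundary regularity was observed by Flandoli [Fl]. It is overcome by the weighted theory of Krylov, Lototsky and Kim [KL, Ki]. Motivated by that theory, Heidrich [H] constructed the deterministic Stokes operator on the half-space with weight $\delta^\beta$, $-p-1<\beta<2p-1$, modulo gradients when $\beta\ge p-1$. He proved that it has a bounded $H^\infty$-calculus.

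### 1.3 Results

Put $L^p_\gamma=L^p(\mathcal O,\delta^\gamma dx)$. For $k\ge0$ let $K^k_{p,\gamma}$ be the space with norm $\sum_{|\alpha|\le k}\|\delta^{|\alpha|}\partial^\alpha u\|_{L^p_\gamma}$. Let $K^{-1}_{p,\gamma}$ be the dual of $K^1_{p',\gamma'}$, where $\gamma'=-\gamma/(p-1)$. For given $(p,\gamma)$ write

$$X^k=K^{k+1}_{p,\gamma-p},\qquad Y^k=K^k_{p,\gamma},\qquad Z^k=K^{k-1}_{p,\gamma+p}.$$

For $\gamma=0$, Hardy's inequality gives $(X^0,Y^0,Z^0)=(W^{1,p}_0,L^p,W^{-1,p})$. Set

$$\kappa=\max_\Gamma\frac{\sum_n(b_n\cdot\mathbf n)^2}{2\,a\mathbf n\cdot\mathbf n}\in[0,1).$$

Call $(p,\gamma)$ *admissible* if

$$2\le p<\infty,\qquad p-1-\frac p{1+\kappa(p-1)}<\gamma<p-1 .$$

This always includes $p-2\le\gamma<p-1$. If the $b_n$ are tangent to $\Gamma$, it is the full range $-1<\gamma<p-1$.

A *Serrin pair* is a pair $(s,q)$ with $2/s+d/q=1$ and $d<q\le\infty$. A *local variational solution* is a solution on a stochastic interval $[0,\tau)$ with paths in $C([0,\tau);L^2_\sigma)\cap L^2_{\rm loc}([0,\tau);V)$. A *local solution* of (NS) is one whose paths also lie in $L^{d+2}_{\rm loc}([0,\tau);L^{d+2})$.

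**Theorem 1 (well-posedness).** Let $u_0$ take values in $L^d_\sigma$. Then (NS) has a local solution $(u,\tau)$, with $\tau>0$ a.s., of which every other local solution is a restriction. It has the following properties.

**(a)** Almost surely $u\in C([0,\tau);L^d)\cap C((0,\tau);L^p)$ for all $p<\infty$. If $u_0\in L^p$ a.s., with $d\le p<\infty$, then $u\in C([0,\tau);L^p)$.

**(b)** Let $(u',\tau')$ be the solution starting from $u_0'$. Let $\sigma\le\tau\wedge\tau'\wedge T$ be a stopping time such that $u$ and $u'$ have norm at most $M$ in $L^{d+2}((0,\sigma)\times\mathcal O)$. Then
$$\mathbf E\sup_{t<\sigma}\|u-u'\|_d^d\le C_{M,T}\,\mathbf E\|u_0-u_0'\|_d^d .$$

**(c)** For each Serrin pair, a.s. on $\{\tau<\infty\}$ one has $\|u\|_{L^s(t_0,\tau;L^q)}=\infty$ for all $t_0<\tau$.

**(d)** Under $(H_k)$, $u\in L^p_{\rm loc}((0,\tau);X^k)$ a.s. for every admissible $(p,\gamma)$. If all $(H_k)$ hold, then $u\in C((0,\tau);C^\infty(\mathcal O))$ a.s.

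**(e)** If $d=2$, then $\tau=\infty$ a.s. In every dimension, if $\vartheta=1$ and $c_n=0$, then $\mathbf P(\tau<\infty)\le C\,\mathbf E\|u_0\|_d^d$.

**Theorem 2 (stochastic maximal regularity).** Assume $(H_k)$. Let $(p,\gamma)$ be admissible, $T<\infty$ and $\Omega_T=\Omega\times(0,T)$. For $f\in L^p(\Omega_T;Z^k)$ and $g\in L^p(\Omega_T;Y^k(\ell^2))$, problem (S) with $u(0)=0$ has a unique solution $u\in L^p(\Omega_T;X^k)$. It satisfies

$$\mathbf E\int_0^T\|u\|^p_{X^k}\,dt\le C\,\mathbf E\int_0^T\big(\|f\|^p_{Z^k}+\|g\|^p_{Y^k(\ell^2)}\big)\,dt.$$

It is the variational solution if also $(f,g)\in L^2(\Omega_T;H^{-1}\times L^2(\ell^2))$.

For tangential noise this contains unweighted maximal regularity in $W^{1,p}_0$ for every $p\ge2$. With $k=1$ it also bounds $D^2u$ in $L^p_\beta$ throughout Heidrich's upper range $p-1<\beta<2p-1$.

Under $(H_1)$, Theorem 1(d) shows that for positive times (NS) holds in $L^p_{\gamma+p}$ modulo gradients. Thus $u$ is a strong solution in a weighted space. The weight cannot be removed.

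**Theorem 3 (sharpness).** Consider a single noise $B=b\cdot\nabla+c$ with $0\ne b\in C^\infty_{c,\sigma}$, and either $c=0$ or $cu=u^j\nabla b^j$. There is an open dense set $G\subset L^d_\sigma$ with the following property. For $u_0\in G$ there is a stopping time $0<\tau_0\le\tau$ such that, for each $p\in[2,\infty)$, a.s. for all $0<t_1<t_2<\tau_0$,

$$\int_{t_1}^{t_2}\!\!\int_{\mathcal O}|D^2u|^p\delta^\beta\,dx\,dt<\infty\quad\Longleftrightarrow\quad\beta>p-1 .$$

In particular, for $d=2,3$ there are $u_0\in C^\infty_{c,\sigma}$ for which (NS) has no solution in $C_tV\cap L^2_tH^2$ up to any positive stopping time.

We do not treat merely Hölder noise or data of negative smoothness. For $d=2$, the existence and uniqueness statements of Theorem 1 are classical.

### 1.4 Method

Ukai [U] reduced the half-space Stokes system to Dirichlet heat equations. Maekawa and Miura [MM] extended the underlying isomorphism to Lipschitz graph domains.

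We construct such a transform on a bounded domain. For solenoidal $u$, its value at small distance $y$ from $\Gamma$ is the trace of the Helmholtz projection of $u$ *in the inner domain* $\{\delta>y\}$. It annihilates the pressure exactly and preserves the Dirichlet condition. On solenoidal fields it commutes with every $b\cdot\nabla$ up to an operator of order zero. Thus (S) becomes a lower-order perturbation of $d$ scalar equations.

## 2. Preliminaries

Let $1<p<\infty$ and $-1<\gamma<p-1$. Cutting off and mollifying shows that $C_c^\infty$ is dense in any finite intersection of spaces $K^k_{p,\beta}$. Each $\partial_i$ maps $X^k\to Y^k$ and $Y^k\to Z^k$. Also $X^k\subset Y^k\subset Z^k$. The first embedding is compact, by Rellich's theorem and the gain of a factor $\delta$. Since $X^0\subset L^p\cap W^{1,1}_0$, solenoidal fields in $X^0$ belong to $L^p_\sigma$.

If $\Delta\pi=\operatorname{div}f$, interior estimates on Whitney balls give

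$$\|\pi\|_{Y^k}\lesssim\|\pi\|_{Y^0}+\|f\|_{Z^k},\qquad\|\nabla\pi\|_{Y^k}\lesssim\|\nabla\pi\|_{Y^0}+\|f\|_{Y^k}.\tag{2.1}$$

The weight $\delta^\gamma$ is in $A_p$, so $P$ is bounded on $Y^0$ [Fr]. By (2.1) it is bounded on $Y^k$.

By Hardy's inequality and Hahn–Banach, each $f\in Z^0$ equals $\partial_iF^i$ with $\|F\|_{Y^0}\lesssim\|f\|_{Z^0}$. Write $(I-P)F^i=\nabla\pi^i$ and $\pi=\partial_i\pi^i$. Then (2.1) shows:

$$\text{for }f\in Z^k\text{ there is }\pi\text{ with }\Delta\pi=\operatorname{div}f\text{ and }\|\nabla\pi\|_{Z^k}\lesssim\|f\|_{Z^k}.\tag{2.2}$$

We use four standard results. Here $\Psi^m$ denotes the classical pseudodifferential operators of order $m$ on $\Gamma$.

**(Q1) Variational theory** [KR, K3]. Coercive linear equations with $L^2$ data have unique variational solutions. Solutions whose data agree up to a stopping time agree up to that time. Itô's formula holds for $\int\phi(v)\omega\,dx$ if $\omega\in C^\infty(\overline{\mathcal O})$, $\phi\in C^2$, $\phi(0)=\phi'(0)=0$ and $\phi''$ is bounded.

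**(Q2) Whole-space estimate** [K1, K2]. Let $p\ge2$ and $j\ge0$. Let $a$ and the $\ell^2$-valued field $(b_n)$ be bounded in $C^{j+1}(\mathbb R^d)$ and uniformly parabolic. On a bounded time interval, the variational solution of
$$dv=[\operatorname{div}(a\nabla v)+f]dt+\sum_n[b_n\cdot\nabla v+g_n]dW^n,\qquad v(0)=0,$$
is bounded in $L^p_{\omega,t}W^{j+1,p}$ by the norm of $(f,g)$ in $L^p_{\omega,t}(W^{j-1,p}\times W^{j,p}(\ell^2))$.

**(Q3) Pseudodifferential operators** [T1; T2, §3.6]. Elements of $\Psi^m$ map $W^{j+m,p}(\Gamma)$ to $W^{j,p}(\Gamma)$. Dirichlet-to-Neumann maps lie in $\Psi^1$, have principal symbol $|\xi|$, and depend smoothly on smooth deformations of the domain. For $R\in\Psi^1$, Calderón's commutator estimate gives $\|[R,\phi]\|_{L^p\to L^p}\lesssim\|\phi\|_{C^1}$.

**(Q4) Deterministic maximal regularity.** Let $A_y\in\Psi^1$, $0\le y\le y_0$, be a smooth family with principal symbols $|\xi|_{g_y}$ for Riemannian metrics $g_y$. Then $\partial_yw+A_yw=\varphi$, $w(0)=0$, is uniquely solvable, and for $j\in\mathbb Z$ and $r\le y_0$,
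$$\int_0^r\|w\|^p_{W^{j,p}(\Gamma)}dy\le C_j\int_0^r\|\varphi\|^p_{W^{j-1,p}(\Gamma)}dy .$$
Indeed, $(1-\Delta_{g_y})^{1/2}$ has maximal regularity on $L^p$ by [L], and hence on every $W^{j,p}$. It differs from $A_y$ by a bounded operator. The non-autonomous statement follows from continuity in $y$ [PS].

## 3. The transform

**Proposition 4.** There are linear operators $\mathcal U$ and $\mathcal R$ on vector fields, depending only on $\mathcal O$, such that the following holds for all $1<p<\infty$, $-1<\gamma<p-1$ and $k\ge0$.

1. $\mathcal U$ annihilates gradients. It is bounded on $Y^k$, on $Z^k$, and from the solenoidal fields in $X^k$ to $X^k$.
2. $\mathcal R$ is bounded on $L^p$ and on $X^k$, and $\mathcal R\mathcal Uu=u$ for $u\in L^p_\sigma$.
3. Let $b$ be a vector field and $a$ a matrix field, both in $C^{k+1}(\overline{\mathcal O})$. For solenoidal $u\in X^0$,
$$\mathcal U(b\cdot\nabla u)=b\cdot\nabla\mathcal Uu+Q_bu,\qquad\mathcal U\operatorname{div}(a\nabla u)=\operatorname{div}(a\nabla\mathcal Uu)+Q_au.$$
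The linear operators $Q_b,Q_a$ do not depend on $p,\gamma,k$, and
$$\|Q_b\|_{Y^k\to Y^k}\lesssim\|b\|_{C^{k+1}},\qquad\|Q_a\|_{Y^k\to Z^k}\lesssim\|a\|_{C^{k+1}} .$$

*Proof.* **Step 1: construction.** Choose $\ell>0$ such that $(z,y)\mapsto z+y\mathbf n(z)$ gives smooth coordinates $\Gamma\times[0,5\ell]$ on a collar. Identify the boundary $\Gamma_y$ of the connected domain $\mathcal O_y=\{\delta>y\}$ with $\Gamma$. In the collar $\partial_i=\mathbf n^i\partial_y+D_i$, where $D_i$ is tangent to $\Gamma_y$. With $u_\perp=u\cdot\mathbf n$,

$$\operatorname{div}u=\partial_yu_\perp+D_iu^i.\tag{3.1}$$

Let $m_y$ denote the mean over $\Gamma_y$. For a function $\psi$ on $\Gamma$, let $\mathcal N_y\psi$ be harmonic in $\mathcal O_y$ with $\mathbf n\cdot\nabla\mathcal N_y\psi=\psi-m_y\psi$ on $\Gamma_y$. If $\Lambda_y$ is the Dirichlet-to-Neumann map of $\mathcal O_y$, then

$$S_y\psi:=\nabla\mathcal N_y\psi|_{\Gamma_y}=\mathbf n(\psi-m_y\psi)-D(\Lambda_y+m_y)^{-1}\psi.\tag{3.2}$$

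By (Q3), $S_y$ is a smooth family in $\Psi^0$. Uniqueness for the Neumann problem gives

$$S_y(\mathbf n\cdot\nabla h)=\nabla h|_{\Gamma_y}\quad\text{for harmonic }h\in C^\infty(\overline{\mathcal O_y}).\tag{3.3}$$

Take a smooth cutoff $\zeta=\zeta(\delta)$, equal to $1$ for $\delta\le3\ell$ and to $0$ for $\delta\ge4\ell$. Take $\eta\in C_c^\infty(\ell,2\ell)$ with $\int\eta=1$. For scalar $w$ on the collar and vector fields $u$ on $\mathcal O$, define

$$\mathcal Sw=\zeta\,S_yw(\cdot,y)+(1-\zeta)\int\eta(s)\,\nabla\mathcal N_sw(\cdot,s)\,ds,\qquad Ju=u-\mathcal Su_\perp .$$

The second term of $\mathcal S$ has a kernel in $C_c^\infty(\mathcal O\times\mathcal O)$. By (3.3),

$$J\nabla h=0\quad\text{for every }h\text{ harmonic in }\mathcal O,\tag{3.4}$$

whatever the behaviour of $h$ at $\Gamma$.

Let $\mathfrak T$ be the class of finite sums of operators of three kinds:

- multiplications by functions in $C^\infty(\overline{\mathcal O})$;
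- smooth families in $\Psi^0$, acting on the slices $\Gamma_y$ and vanishing for $y\ge4\ell$;
- operators with kernel in $C_c^\infty(\mathcal O\times\mathcal O)$.

Commuting a smooth family in $\Psi^0$ with $\partial_y$ or $D_i$ gives another such family, and these families commute with powers of $y$. So operators in $\mathfrak T$ are bounded on $K^k_{p,\beta}$ for all $k\ge0$ and $\beta\in\mathbb R$. The class is closed under transposition. Hence its elements act on distributions and are also bounded for $k=-1$. Clearly $J\in\mathfrak T$.

Define
$$\mathcal Uf=J(f-\nabla\pi),\qquad\text{where }\pi\text{ is any distribution with }\Delta\pi=\operatorname{div}f .$$
By (3.4) and Weyl's lemma, the choice of $\pi$ is irrelevant. Thus $\mathcal U$ kills gradients, equals $J$ on solenoidal fields, and equals $JP$ on $Y^k$. Together with (2.2), this proves assertion 1.

**Step 2: the left inverse.** On the collar put $\Pi u=u-S_yu_\perp$. On each $\Gamma_y$, the field $\mathcal Sw$ is the trace of the gradient of a function harmonic in $\mathcal O_y$. Hence $\Pi\mathcal S=0$ by (3.3), and $\Pi J=\Pi$.

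Let $A_y\psi=D_i(S_y\psi)^i$. Since $\mathbf n^iD_i=0$ and $D_iD_i=\Delta_{\Gamma_y}$, formula (3.2) shows that $A_y\in\Psi^1$ has principal symbol $|\xi|$. Given $v$, use (Q4) to solve

$$\partial_yw+A_yw=-D_i(\Pi v)^i\quad(0<y<5\ell),\qquad w(0)=0,\tag{3.5}$$

and set $\mathcal Rv=v+\mathcal Sw$.

Let $u\in C^\infty_{c,\sigma}$ and $v=Ju$. Inserting $u=\Pi v+S_yu_\perp$ in (3.1) shows that $u_\perp$ solves (3.5). Therefore $\mathcal RJu=u$.

It remains to bound $\mathcal R$ on $K^k_{p,\beta}$ for $\beta\le0$ and $k\ge0$. Let $v\in C_c^\infty$, so that $w$ is smooth and vanishes for small $y$. By (Q4) with $j=0$,
$$\int_0^r\|w\|_p^p\,dy\le C\int_0^r\|v\|_p^p\,dy\qquad(r\le5\ell).$$
Since $y^\beta=(5\ell)^\beta+|\beta|\int_y^{5\ell}r^{\beta-1}dr$, it follows that $\|w\|_{L^p_\beta}\lesssim\|v\|_{L^p_\beta}$.

For $j\ge1$, the function $w_j=y^{j+\beta/p}w$ satisfies
$$\partial_yw_j+A_yw_j=-y^{j+\beta/p}D_i(\Pi v)^i+(j+\beta/p)\,w_{j-1}.$$
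By (Q4) and induction, $\|w_j\|_{L^p_yW^{j,p}}\lesssim\|v\|_{K^j_{p,\beta}}$. This controls the tangential derivatives. Differentiating (3.5) in $y$ controls the others, by induction on the number of normal derivatives. Assertion 2 follows by density.

**Step 3: commutators with $J$.** Write $\partial_b=b\cdot\nabla$. In the collar $\partial_b=b_\perp\partial_y+b^iD_i$. Direct computation gives
$$J\partial_bu-\partial_bJu=[\partial_b,\mathcal S]u_\perp+\mathcal S(u\cdot\partial_b\mathbf n)$$
and
$$[\partial_b,\zeta S_y]=(\partial_b\zeta)S_y+\zeta\Big(b_\perp(\partial_yS_y)+b^i[D_i,S_y]+[b^i,S_y]D_i+[b_\perp,S_y]\partial_y\Big).$$

Only the last term contains a normal derivative. It acts on $u_\perp$, and for solenoidal $u$ we can replace $\partial_yu_\perp$ by $-D_iu^i$, by (3.1).

By (Q3), the operator
$$[\phi,S_y]D_i=[\phi,S_yD_i]+S_y(D_i\phi)$$
has norm $\lesssim\|\phi\|_{C^1}$ on $L^p(\Gamma)$. Commuting it with $\partial_y$ or $D_j$ gives operators of the same form, with at most one more derivative on $\phi$. Its norm on $K^k_{p,\beta}$ is therefore $\lesssim\|\phi\|_{C^{k+1}}$. The smoothing part of $\mathcal S$ is handled by integration by parts. Thus, for solenoidal $u\in W^{1,p}_{\rm loc}$,

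$$J\partial_bu=\partial_bJu+C_bu,\qquad\|C_b\|_{Y^k\to Y^k}\lesssim\|b\|_{C^{k+1}}.\tag{3.6}$$

For a constant field $b=e_i$ we have $C_{e_i}\in\mathfrak T$, and the identity holds for all solenoidal distributions.

**Step 4: commutators with $\mathcal U$.** Put
$$\mathcal L_bu=\partial_j(b^ju-u^jb),\qquad M_bu=(\operatorname{div}b)u-u\cdot\nabla b .$$
The field $\mathcal L_bu$ is always solenoidal. If $u$ is solenoidal, then $\partial_bu=\mathcal L_bu-M_bu$. So (3.6) gives the first identity of assertion 3, with $Q_b=C_b+(J-\mathcal U)M_b$.

Let $a^i$ be the rows of $a$. Then $\operatorname{div}(a\nabla u)=\partial_i\mathcal L_{a^i}u-\partial_iM_{a^i}u$. Applying (3.6) twice gives the second identity, with
$$Q_a=\partial_i(C_{a^i}+JM_{a^i})+C_{e_i}\mathcal L_{a^i}-\mathcal U\partial_iM_{a^i}.$$
Each term maps $Y^k$ to $Z^k$ with the stated bound. ∎

## 4. Two scalar estimates

Consider the scalar Dirichlet problem

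$$dv=[\operatorname{div}(a\nabla v)+f]\,dt+\sum_n[b_n\cdot\nabla v+g_n]\,dW^n,\qquad v|_\Gamma=0.\tag{D}$$

The methods of this section are known; see [DMS] and [KL, Ki]. We prove the precise forms that we need.

For $2\le p<\infty$ and a Serrin pair $(s,q)$, define

$$\mathbb S^p_{s,q}=L^{\frac{ps}{s-2}}\big(0,T;L^{\frac{pq}{q-2}}\big),\qquad\mathbb F^p_{s,q}=L^\alpha(0,T;W^{-1,m}),$$

where $\frac1\alpha=\frac1s+\frac{s-2}{ps}$ and $\frac1m=\frac1q+\frac{q-2}{pq}$. Then $2\le\alpha,m<\infty$. The pair $(2,\infty)$ gives the spaces $L^\infty_tL^p$ and $L^2_tW^{-1,p}$. Hölder's inequality gives

$$\|\operatorname{div}F\|_{\mathbb F^p_{s,q}}\lesssim\|U\|_{L^s_tL^q}\|z\|_{\mathbb S^p_{s,q}}\qquad\text{if }|F|\le|U||z|.\tag{4.1}$$

For $w$ vanishing on $\Gamma$, the Gagliardo–Nirenberg inequality gives

$$\|w\|_{\mathbb S^2_{s,q}}\lesssim\|w\|_{L^\infty_tL^2}+\|\nabla w\|_{L^2_tL^2}.\tag{4.2}$$

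Fix a Serrin pair and put $\mathcal E^p=C([0,T];L^p)\cap\mathbb S^p_{s,q}\cap\mathbb S^p_{d+2,d+2}$.

**Lemma 5.** For any Serrin pair $(s',q')$, the variational solution of (D) satisfies

$$\mathbf E\|v\|^p_{\mathcal E^p}\le C\,\mathbf E\Big(\|v(0)\|_p^p+\|f\|^p_{\mathbb F^p_{s',q'}}+\|g\|^p_{L^2_tL^p(\ell^2)}\Big).\tag{4.3}$$

The same bound holds for $\mathbf E\iint|v|^{p-2}|\nabla v|^2$.

*Proof.* Define $\phi=\phi_N$ by $\phi(0)=\phi'(0)=0$ and $\phi''(r)=p(p-1)(|r|\wedge N)^{p-2}$. Uniformly in $N$,
$$|\phi'|^2\lesssim\phi\,\phi'',\qquad\phi''\lesssim\phi^{1-2/p},\qquad|\phi'|\lesssim\phi^{1-1/p}.$$
The quantity $\Phi=\sup_t\int\phi(v)+\iint\phi''(v)|\nabla v|^2$ has finite expectation. Applying (4.2) to $\phi(v)^{1/2}$ gives $\|\phi(v)^{1/p}\|^p_{\mathbb S^p}\lesssim\Phi$ for every Serrin pair.

Write $f=\operatorname{div}F$ with $F=\nabla\Delta_{\rm Dir}^{-1}f$. Since $\operatorname{div}b_n=0$, we have $\int\phi'(v)\,b_n\cdot\nabla v=0$. Itô's formula and parabolicity give
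$$\Phi\lesssim\|v(0)\|_p^p+\iint\phi''(v)(|F|^2+|g|^2)+\sup_t\Big|\sum_n\int_0^t(\phi'(v),g_n)\,dW^n\Big| .$$
By Hölder's inequality, the middle term is $\lesssim\Phi^{1-2/p}(\|f\|^2+\|g\|^2)$, with the norms of (4.3). The square root of the quadratic variation of the martingale is $\lesssim\Phi^{1-1/p}\|g\|$. The Burkholder–Davis–Gundy and Young inequalities now bound $\mathbf E\Phi$ by the right side of (4.3). Let $N\to\infty$.

For bounded smooth data, the estimate with exponent $p+1$ gives $v\in L^\infty_tL^{p+1}\cap C_tL^2\subset C_tL^p$. Continuity for general data follows by density. ∎

**Lemma 6.** Assume $(H_k)$ and let $(p,\gamma)$ be admissible. For data as in Theorem 2, problem (D) with $v(0)=0$ has a unique solution in $L^p(\Omega_T;X^k)$. For $t\le T$,

$$\mathbf E\|v(t)\|^p_{Z^k}+\mathbf E\int_0^t\|v\|^p_{X^k}\le C\,\mathbf E\int_0^t\big(\|f\|^p_{Z^k}+\|g\|^p_{Y^k(\ell^2)}\big).\tag{4.4}$$

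It is the variational solution if the data also lie in the $L^2$ classes.

*Proof.* For existence and consistency, it suffices by density to prove (4.4) for the variational solution with bounded simple $C_c^\infty$-valued data.

*Order zero.* Let $\rho\in C^\infty(\overline{\mathcal O})$ be positive in $\mathcal O$ and equal to $\delta$ near $\Gamma$. Put
$$r=\rho+\varepsilon,\qquad\mu=\gamma+2-p<1,\qquad w=|v|^{p/2},\qquad I=\int\big(w^2r^{\mu-2}+|\nabla w|^2r^\mu\big).$$
Lemma 5 lets us pass to the limit in Itô's formula for $\int\phi_N(v)r^\mu$. The terms in the drift of $\int w^2r^\mu$ that involve neither $f$ nor $g$ are

$$-\frac{4(p-1)}p\int\hat a\nabla w\cdot\nabla w\;r^\mu-\mu(1-\mu)\int a\nabla\rho\cdot\nabla\rho\;w^2r^{\mu-2}+O\Big(\int w^2r^{\mu-1}\Big).\tag{4.5}$$

Expand $\int\hat a\xi\cdot\xi\,r^\mu\ge0$ with $\xi=\nabla w-\frac{1-\mu}2\,w\nabla\rho/r$, and integrate by parts. This gives Hardy's inequality in the form
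$$\int\hat a\nabla w\cdot\nabla w\;r^\mu\ge\frac{(1-\mu)^2}4\int\hat a\nabla\rho\cdot\nabla\rho\;w^2r^{\mu-2}-C\int w^2r^{\mu-1}.$$
After inserting it in (4.5), the coefficient of $-w^2r^{\mu-2}$ is a $C^1$ function whose value on $\Gamma$ is at least
$$(1-\mu)\,(a\mathbf n\cdot\mathbf n)\Big[1-(1-\mu)\frac{1+\kappa(p-1)}p\Big].$$
This is positive by admissibility. So the coefficient is at least $c-Cr$ on $\mathcal O$, for some $c>0$. Keeping a small part of the gradient term and using Young's inequality, we bound (4.5) by $-c'I+C\int w^2r^\mu$, uniformly in $\varepsilon$.

Let $\chi_\varepsilon$ be a cutoff equal to $0$ for $\delta\le\varepsilon$ and to $1$ for $\delta\ge2\varepsilon$, with $|\nabla\chi_\varepsilon|\lesssim1/\delta$. On its support $r\approx\delta$. For small $\varepsilon$ it equals $1$ near the support of the data. Since $p'\le2$,
$$\big\|\chi_\varepsilon|v|^{p-2}v\,r^\mu\big\|^{p'}_{K^1_{p',\gamma'-p'}}\lesssim I .$$
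Hence the term containing $f$ is $\lesssim\|f\|_{Z^0}I^{1/p'}$. By Hölder's inequality, the terms containing $g$ are $\lesssim\|g\|_{Y^0}I^{1/p'}+\|g\|^2_{Y^0}I^{1-2/p}$. Apply Young's and Gronwall's inequalities and let $\varepsilon\to0$. This gives

$$\mathbf E\int_0^t\|v\|^p_{L^p_{\gamma-p}}\lesssim\mathbf E\int_0^t\big(\|f\|^p_{Z^0}+\|g\|^p_{Y^0}\big).\tag{4.6}$$

*Derivatives.* Cover $\mathcal O$ by balls $B(x_i,r_i)$ with $r_i=\delta(x_i)/8$ whose doubles have bounded overlap. For each $i$, divide time into intervals of length $r_i^2$. For each resulting cylinder take a cutoff $\chi$, equal to $1$ on it and supported in its double. Then $\chi v$ solves a whole-space equation with zero initial value and data
$$\chi f+v\,\partial_t\chi-a\nabla\chi\cdot\nabla v-\operatorname{div}(v\,a\nabla\chi),\qquad\chi g_n-v\,b_n\cdot\nabla\chi .$$
Rescale parabolically to unit size. Extend the coefficients by composing with a fixed smooth map $\mathbb R^d\to B_4$ that has bounded derivatives and is the identity on $B_2$. Apply (Q2), scale back, multiply by $r_i^{\gamma-p}$ and sum. For $0\le j\le k$ this gives
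$$\mathbf E\int_0^t\|v\|^p_{K^{j+1}_{p,\gamma-p}}\lesssim\mathbf E\int_0^t\big(\|v\|^p_{K^j_{p,\gamma-p}}+\|f\|^p_{Z^j}+\|g\|^p_{Y^j}\big).$$
Induction from (4.6) bounds the integral in (4.4). The bound for $v(t)$ in $Z^k$ then follows from the equation and the Burkholder–Davis–Gundy inequality.

*Uniqueness.* Suppose $v\in L^p(\Omega_T;X^0)$ solves (D) with zero data. Then $\chi_\varepsilon v$ is the variational solution with data
$$-a\nabla\chi_\varepsilon\cdot\nabla v-\operatorname{div}(v\,a\nabla\chi_\varepsilon),\qquad-v\,b_n\cdot\nabla\chi_\varepsilon .$$
These tend to zero in $L^p(\Omega_T;Z^0\times Y^0(\ell^2))$. So $v=0$ by (4.4). ∎

## 5. The Stokes system

Let $u\in X^0$ be solenoidal. Then $\mathcal L_{b_n}u$ is the divergence of an antisymmetric tensor with entries in $X^0$. It is therefore a limit in $Y^0$ of fields in $C^\infty_{c,\sigma}$, and is fixed by $P$. Hence

$$PB_nu=b_n\cdot\nabla u+N_nu,\qquad N_nu:=Pc_nu-(I-P)(u\cdot\nabla b_n),\tag{5.1}$$

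and

$$\mathcal Au=\operatorname{div}(a\nabla u)+\frac\vartheta2\sum_n\big(c_n\,b_n\cdot\nabla u+B_nN_nu\big).\tag{5.2}$$

Under $(H_k)$, each $N_n$ is bounded on $Y^k$, and the sum in (5.2) is bounded from $Y^k$ to $Z^k$. In particular
$$2\langle\mathcal Au,u\rangle+\sum_n\|PB_nu\|_2^2\le-\nu_0\|\nabla u\|_2^2+C\|u\|_2^2\qquad(u\in V),$$
so (Q1) applies to (S).

By Proposition 4 and (5.2), for solenoidal $u\in X^0$,
$$\mathcal U\mathcal Au=\operatorname{div}(a\nabla\mathcal Uu)+\mathcal Qu,\qquad\mathcal UB_nu=b_n\cdot\nabla\mathcal Uu+\mathcal Q_nu.$$
Here $\mathcal Q:Y^k\to Z^k$ and $(\mathcal Q_n):Y^k\to Y^k(\ell^2)$ are bounded for all $p\ge2$ and $-1<\gamma<p-1$. The second bound uses Minkowski's inequality.

Let $u$ solve (S), either variationally or in the class of Theorem 2. By de Rham's theorem, the integrated equation with the outer projections omitted holds up to a gradient. Applying $\mathcal U$ shows that $v=\mathcal Uu$ solves

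$$dv=[\operatorname{div}(a\nabla v)+\mathcal Q\mathcal Rv+\mathcal Uf]\,dt+\sum_n[b_n\cdot\nabla v+\mathcal Q_n\mathcal Rv+\mathcal Ug_n]\,dW^n,\qquad v|_\Gamma=0,\tag{5.3}$$

and $u=\mathcal Rv$. There is no pressure in (5.3), and its principal part is diagonal.

Define Picard iterates for (5.3) as follows. Put $v^0=0$, and obtain $v^{i+1}$ by solving (D) componentwise with $\mathcal Rv^i$ in place of $\mathcal Rv$. Put $z^i=v^{i+1}-v^i$.

**Proposition 7.** Estimate (4.3) holds for the variational solution $u$ of (S).

*Proof.* The operator $\mathcal U$ is bounded on the data spaces. The operators $\mathcal Q\mathcal R:L^p\to W^{-1,p}$ and $(\mathcal Q_n\mathcal R):L^p\to L^p(\ell^2)$ are bounded. Lemma 5 bounds $z^0$ by the data. With the pair $(2,\infty)$ it also gives
$$\mathbf E\|z^i\|^p_{\mathcal E^p(0,t)}\le C\int_0^t\mathbf E\|z^{i-1}\|^p_{\mathcal E^p(0,t')}\,dt' .$$
So the iterates converge in $L^p(\Omega;\mathcal E^p)$, and the limit satisfies (4.3). The same inequality with $p=2$, applied to $v^i-\mathcal Uu$, identifies the limit as $\mathcal Uu$. Finally, $\mathcal R$ is bounded on $\mathcal E^p$. ∎

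**Proof of Theorem 2.** The operator $\mathcal R:X^k\to Y^k$ is compact. The space $X^k$ is reflexive and embeds injectively in $Z^k$. Hence, for every $\varepsilon>0$,
$$\|\mathcal Rv\|_{Y^k}\le\varepsilon\|v\|_{X^k}+C_\varepsilon\|v\|_{Z^k}.$$
Let $e_i(t)$ be the left side of (4.4) for $z^i$. Lemma 6 gives
$$e_i(t)\le\tfrac14e_{i-1}(t)+C\int_0^te_{i-1}.$$
For large $\lambda$, the quantity $\sup_te^{-\lambda t}e_i(t)$ is at least halved at each step. So the iterates converge in $L^p(\Omega_T;X^k)$, with limit bounded by the data.

If the data also lie in the $L^2$ classes, the limit is $\mathcal Uu$ for the variational solution $u$, as in Proposition 7. Since $\mathcal R$ is bounded on $X^k$, the field $u=\mathcal R\mathcal Uu$ satisfies the claimed estimate. General data are treated by density.

If $u\in L^p(\Omega_T;X^k)$ solves (S) with zero data, the same inequality applied to $\mathcal Uu$ gives $\mathcal Uu=0$. Thus $u=0$. ∎

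## 6. Proof of Theorem 1

**Lemma 8.** Let $2\le p<\infty$, let $(s,q)$ be a Serrin pair, and let $U$ be a process with $\|U\|_{L^s(0,T;L^q)}\le M$ a.s.

1. For each initial value in $L^p_\sigma$, problem (S) with $g=0$ and $f=-\operatorname{div}(U\otimes z)$ has a variational solution $z$ with paths in $\mathcal E^p$.
2. Let $z$ be a local variational solution of (S) on $[0,\sigma)$, $\sigma\le T$, extended by zero. Suppose $g=0$ and $f=\operatorname{div}F$ with $|F|\le|U||z|$. If $\mathbf E\|z\|^p_{\mathbb S^p_{s,q}}<\infty$, then $\mathbf E\sup_t\|z\|_p^p\le C_{M,T}\mathbf E\|z(0)\|_p^p$. If $z(0)=0$, then $z=0$, without any moment assumption.

*Proof.* Let $\sigma_j=T\wedge\inf\{t:\int_0^t\|U\|_q^s\ge j\varepsilon^s\}$. These stopping times reach $T$ after a bounded number of steps.

For assertion 1, localize on $\mathscr F_0$ so that the initial value is bounded. Suppose $z$ has been constructed on $[0,\sigma_j]$. Map $w\in L^p(\Omega;\mathcal E^p)$ to the solution of (S) with forcing
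$$-\operatorname{div}\big(1_{[0,\sigma_j]}U\otimes z+1_{(\sigma_j,\sigma_{j+1}]}U\otimes w\big).$$
By Proposition 7 and (4.1), this map is a contraction for small $\varepsilon$. Its fixed point extends $z$ to $[0,\sigma_{j+1}]$.

For assertion 2, let $x_j=\mathbf E\|1_{[0,\sigma_j)}z\|^p_{\mathbb S^p_{s,q}}$. Before time $\sigma\wedge\sigma_{j+1}$, the process $z$ agrees with the global solution whose forcing is switched off at that time. Hence
$$x_{j+1}\le C\big(\mathbf E\|z(0)\|_p^p+M^px_j+\varepsilon^px_{j+1}\big).$$
Absorb the last term, iterate, and apply Proposition 7 once more. For the final claim take $p=2$, and stop $z$ when its energy norm reaches $N$. Then (4.2) supplies the moment assumption. ∎

Put $r=d+2$. Then $\mathbb S^d_{r,r}=L^r_{t,x}$ and $\mathbb F^d_{r,r}=L^{r/2}_tW^{-1,r/2}$.

**Uniqueness and (b).** Apply Lemma 8(2) to $z=u-u'$, with the pair $(r,r)$ and with $U=|u|+|u'|$ switched off when its $L^r_{t,x}$ norm reaches a given level. The final claim of the lemma gives uniqueness. The case $p=d$ gives (b).

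**Existence.** Localize so that $\|u_0\|_d$ is bounded, and fix $T$. We use the truncation of de Bouard and Debussche [BD]. Start with $\sigma_0=0$. Suppose $u$ is a solution on $[0,\sigma_j]$, $\sigma_j\le T$, with
$$\int_0^{\sigma_j}\|u\|_r^r\le j\varepsilon^r,\qquad\text{with equality if }\sigma_j<T.$$

Let $\theta:[0,\infty)\to[0,1]$ be $1$-Lipschitz, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put
$$\Theta(w)(t)=1_{\{t>\sigma_j\}}\,\theta\big(\varepsilon^{-1}\|w\|_{L^r((\sigma_j,t)\times\mathcal O)}\big)\,w(t)\otimes w(t).$$
Write $\theta_w$ for the scalar factor. Pathwise we may assume that the norm of $w'$ reaches $2\varepsilon$ no later than that of $w$. The splitting
$$\Theta(w)-\Theta(w')=(\theta_w-\theta_{w'})\,w\otimes w+\theta_{w'}(w\otimes w-w'\otimes w')$$
then gives $\|\Theta(w)-\Theta(w')\|_{L^{r/2}_{t,x}}\le8\varepsilon\|w-w'\|_{L^r_{t,x}}$.

Map $w$ to the solution of (S) with initial value $u_0$, $g=0$ and
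$$f=-\operatorname{div}\big(1_{[0,\sigma_j]}u\otimes u+\Theta(w)\big).$$
By Proposition 7 this is a contraction on $L^d(\Omega;\mathcal E^d)$, for a small $\varepsilon$ independent of $j$. Its fixed point extends $u$. It solves (NS) until the time $\sigma_{j+1}$ at which its $L^r$ norm after $\sigma_j$ reaches $\varepsilon$; if this does not happen, set $\sigma_{j+1}=T$. Note that $\sigma_1>0$.

Let $j\to\infty$, and patch the solutions for $T=1,2,\dots$ by uniqueness. This gives a local solution $(u,\tau)$ with $u\in C([0,\tau);L^d)$ and

$$\|u\|_{L^r((0,\tau)\times\mathcal O)}=\infty\quad\text{a.s. on }\{\tau<\infty\}.\tag{6.1}$$

By (6.1) and uniqueness, every other local solution is a restriction of it.

**(a)** Suppose $u_0\in L^p$. Apply Lemma 8 with $U=1_{[0,\sigma_j]}u$. Its first part gives a solution in $\mathcal E^p$, and its second part identifies that solution with $u$ up to time $\sigma_j$. Thus
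$$u\in C([0,\tau);L^p)\cap L^{p(d+2)/d}_{\rm loc}([0,\tau);L^{p(d+2)/d}).$$

For general $u_0$, suppose $u\in L^p_{\rm loc}((0,\tau);L^p)$ a.s. By Fubini's theorem, for almost every $t_0$ we have $u(t_0)\in L^p$ a.s. on $\{t_0<\tau\}$. Restarting at such times gives continuity in $L^p$ and improves $p$ to $p(d+2)/d$. Iterate, beginning with $p=d$.

**(c)** Restarting at rational times reduces the claim to $t_0=0$. Let
$$\sigma=\tau\wedge T\wedge\inf\{t<\tau:\|u\|_{L^s(0,t;L^q)}\ge M\}.$$
Lemma 8, with $p=d$ and $U=1_{[0,\sigma)}u$, shows that $u$ agrees on $[0,\sigma)$ with a process in $\mathcal E^d\subset L^r_{t,x}$. By (6.1), the event $\{\tau<T,\ \|u\|_{L^s(0,\tau;L^q)}<M\}$ is null. Let $M,T\to\infty$.

**(d)** Suppose that for some $0\le j\le k$,
$$u\in L^p_{\rm loc}((0,\tau);K^j_{p,0})\quad\text{a.s., for all }p<\infty.\tag{6.2}$$
For $j=0$ this follows from (a).

Let $(p,\gamma)$ be admissible, and let $\chi(t)$ be smooth and vanish near $0$. Then $\chi u$ solves (S) with zero initial value, $g=0$ and $f=\chi'u-\chi\operatorname{div}(u\otimes u)$. Since $\gamma>-1$, we have $K^j_{\tilde p,0}\subset Y^j$ for large $\tilde p$. So (6.2) and Leibniz's rule give $f\in L^p_{\rm loc}([0,\tau);Z^j)$.

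Switch $f$ off at time $\tau$, or earlier when its norm in $L^p_tZ^j\cap L^2_tH^{-1}$ reaches $N$. Theorem 2 and (Q1) then give $\chi u\in L^p_{\rm loc}([0,\tau);X^j)$. Since $X^j\subset K^{j+1}_{p,0}$, we obtain (6.2) for $j+1$. The first claim follows by induction.

If all $(H_k)$ hold, the vorticity $\partial_ju^i-\partial_iu^j$ satisfies an Itô equation without pressure. Its drift and diffusion lie in $L^2_{\rm loc}((0,\tau);H^m_{\rm loc})$ for every $m$. So it is continuous in every $H^m_{\rm loc}$. Since $\Delta u^i=\partial_j(\partial_ju^i-\partial_iu^j)$ and $u\in C_tL^2$, the same holds for $u$.

**(e)** The nonlinearity does not contribute to Itô's formula for $\|u\|_2^2$. Coercivity therefore shows that the energy norm of $u$ on $[0,\tau\wedge T)$ is a.s. finite. If $d=2$, then (4.2) and (6.1) give $\tau=\infty$.

Now let $\vartheta=1$ and $c_n=0$. Then $d\|u\|_2^2=-2\nu\|\nabla u\|_2^2\,dt$, so $\|u(t)\|_2\le e^{-\lambda t}\|u_0\|_2$ for some $\lambda>0$. Let $\sigma\in(0,\infty]$ be the first time at which $\|u\|_{L^r((0,t)\times\mathcal O)}=\varepsilon$, and put $\bar u=1_{[0,\sigma)}u$. By (6.1), $\{\tau<\infty\}\subset\{\sigma<\infty\}$.

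For small $\varepsilon$, Proposition 7 and absorption of the nonlinearity give, uniformly in $t_0\ge0$,
$$\mathbf E\|\bar u\|^d_{L^r((t_0,t_0+2)\times\mathcal O)}\le C\,\mathbf E\|\bar u(t_0)\|_d^d .$$
Put $x_m=\mathbf E\|\bar u\|^d_{L^r((m,m+1)\times\mathcal O)}$. Then $x_0\le C\mathbf E\|u_0\|_d^d$. For $m\ge1$, average over $t_0\in(m-1,m)$ and interpolate $L^d_{t,x}$ between $L^2_{t,x}$ and $L^r_{t,x}$. This gives
$$x_m\le\tfrac12x_{m-1}+Ce^{-d\lambda m}\,\mathbf E\|u_0\|_2^d .$$
Since $d\le r$, we conclude that $\varepsilon^d\,\mathbf P(\sigma<\infty)\le\sum_mx_m\le C\,\mathbf E\|u_0\|_d^d$. ∎

## 7. Proof of Theorem 3

**The set $G$.** By (5.1), outside $\operatorname{supp}b$ we have
$$PBu=-(I-P)(u\cdot\nabla b+cu).$$
There, this is the gradient of a harmonic function with zero Neumann data on $\Gamma$. So $u\mapsto PBu$ extends to a continuous map from $L^2_\sigma$ to the smooth fields on a thin closed collar. The same holds for $\mathcal UBu=JPBu$. The two fields have the same trace on $\Gamma$, since $(PBu)_\perp=0$ there. Let
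$$G=\{u_0\in L^d_\sigma:(PBu_0)|_\Gamma\ne0\}.$$
This is the complement of a closed subspace, so it suffices to show that $G$ is nonempty.

Suppose it is empty, and let $u\in C^\infty_{c,\sigma}$. Then $\nabla\pi=(I-P)Bu$ vanishes on $\Gamma$, so $\pi$ is constant on each component of $\Gamma$. A harmonic polynomial $h$ has zero flux through each component. Hence
$$\int Bu\cdot\nabla h=\int\nabla\pi\cdot\nabla h=0 .$$

If $cu=u^j\nabla b^j$, take $h=x_1$ and $u=\partial_1b$. This gives $\|\partial_1b\|_2^2=0$, so $b=0$.

If $c=0$, take $h=\frac12x\cdot Mx$ with $M$ symmetric and trace-free. Then $\int u\cdot Mb=0$ for all $u\in C^\infty_{c,\sigma}$, so $Mb$ is curl-free. Therefore $Me\cdot\hat b(\xi)=0$ whenever $e\perp\xi\neq0$. For fixed $e\ne0$, the vectors $Me$ fill $\mathbb R^d$. Again $b=0$.

Both cases contradict $b\ne0$. So $G$ is open and dense, and in particular it meets $C^\infty_{c,\sigma}$.

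**The equivalence.** Here $\kappa=0$. So Theorem 1(d) with $k=1$ gives finiteness for $\beta>p-1$. It also gives $u\in L^m_{\rm loc}((0,\tau);W^{1,m}_0\cap W^{2,m}_{\rm loc})$ for all $m<\infty$.

Let $u_0\in G$. Choose a smooth field $\psi$ on $\Gamma$ such that $L(u):=\int_\Gamma PBu\cdot\psi$ does not vanish at $u_0$. Put $\tau_0=\tau\wedge\inf\{t:L(u(t))=0\}$. By continuity, $\tau_0>0$. It suffices to show, for rational $0<t_1<t_2$, that the event
$$\Omega'=\{t_2<\tau_0,\ D^2u\in L^p(t_1,t_2;L^p_{p-1})\}$$
is null.

The field $v=Ju$ satisfies $dv=h\,dt+\mathcal UBu\,dW$, where now
$$h=\nu J\Delta u+\mathcal U\big(\tfrac\vartheta2BPBu-u\cdot\nabla u\big).$$
On $\Omega'$, both $h$ and, in the collar, $\partial_y^2v$ belong to $L^p(t_1,t_2;L^p_{p-1})$.

Choose $\varphi\in C_c^\infty(1,2)$ with $\int\varphi=1$ and $\int y\varphi(y)\,dy=0$. For a field $F$, set
$$[F]_\varepsilon=\int\varepsilon^{-1}\varphi(y/\varepsilon)\int_\Gamma F(z,y)\cdot\psi(z)\,dz\,dy .$$
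Then $[\mathcal UBu]_\varepsilon\to L(u)$ locally uniformly on $[0,\tau)$. Also $|[v]_\varepsilon|\lesssim\varepsilon^{1/2}\|v\|_{H^1_0}$.

On $\Omega'$ there is a better bound. Since $v$ vanishes at $y=0$,
$$v(y)=y\,\partial_yv(2\varepsilon)-\int_0^{2\varepsilon}\min(y,y')\,\partial_y^2v(y')\,dy'\qquad(0<y<2\varepsilon).$$
The first term does not contribute to $[v]_\varepsilon$. Hölder's inequality therefore gives
$$|[v]_\varepsilon|\lesssim\varepsilon\,\|1_{\{\delta<2\varepsilon\}}\partial_y^2v\|_{L^p_{p-1}},\qquad|[h]_\varepsilon|\lesssim\varepsilon^{-1}\|h\|_{L^p_{p-1}} .$$
As $p\ge2$, dominated convergence shows that $\int_{t_1}^{t_2}|[v]_\varepsilon[h]_\varepsilon|\,dt\to0$ on $\Omega'$.

Take a nonzero $0\le\chi\in C_c^\infty(t_1,t_2)$. On $\{t_2<\tau\}$, Itô's formula for $\chi[v]_\varepsilon^2$ gives
$$\int\chi\,[\mathcal UBu]_\varepsilon^2\,dt=-\int\big(\chi'[v]_\varepsilon^2+2\chi[v]_\varepsilon[h]_\varepsilon\big)\,dt-2\int\chi\,[v]_\varepsilon[\mathcal UBu]_\varepsilon\,dW.$$
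The quadratic variation of the last integral tends to zero there. So the right side tends to zero in probability on $\Omega'$. The left side tends to $\int\chi L(u)^2dt$, which is positive on $\Omega'$. Hence $\mathbf P(\Omega')=0$.

Finally, for $d\le3$ we have $V\subset L^{d+2}$. A solution in $C_tV\cap L^2_tH^2$ would thus be a local solution, and so a restriction of $u$. This is impossible by the case $p=2$, $\beta=0$. ∎

## References

[AV1] A. Agresti, M. Veraar, *Stochastic Navier–Stokes equations for turbulent flows in critical spaces*, Comm. Math. Phys. 405 (2024); arXiv:2107.03953.

[AV2] A. Agresti, M. Veraar, *Nonlinear SPDEs and maximal regularity: an extended survey*, arXiv:2501.18561.

[BD] A. de Bouard, A. Debussche, *A stochastic nonlinear Schrödinger equation with multiplicative noise*, Comm. Math. Phys. 205 (1999).

[DMS] L. Denis, A. Matoussi, L. Stoica, *$L^p$ estimates for the uniform norm of solutions of quasilinear SPDE's*, Probab. Theory Related Fields 133 (2005).

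[FG] F. Flandoli, D. Gatarek, *Martingale and stationary solutions for stochastic Navier–Stokes equations*, Probab. Theory Related Fields 102 (1995).

[Fl] F. Flandoli, *Dirichlet boundary value problem for stochastic parabolic equations: compatibility relations and regularity of solutions*, Stochastics Stochastics Rep. 29 (1990).

[Fr] A. Fröhlich, *The Helmholtz decomposition of weighted $L^q$-spaces for Muckenhoupt weights*, Ann. Univ. Ferrara 46 (2000).

[G1] D. Goodair, *Navier–Stokes equations with Navier boundary conditions and stochastic Lie transport: well-posedness and inviscid limit*, arXiv:2308.04290.

[G2] D. Goodair, *High order smoothness for stochastic Navier–Stokes equations with transport and stretching noise on bounded domains*, arXiv:2408.13791.

[G3] D. Goodair, *Infinite boundary friction limit for weak solutions of the stochastic Navier–Stokes equations*, arXiv:2504.06238.

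[GZ] N. Glatt-Holtz, M. Ziane, *Strong pathwise solutions of the stochastic Navier–Stokes system*, Adv. Differential Equations 14 (2009).

[H] E. Heidrich, *The Stokes operator with power weights outside the Muckenhoupt class*, arXiv:2606.31542.

[Ki] K.-H. Kim, *On stochastic partial differential equations with variable coefficients in $C^1$ domains*, Stochastic Process. Appl. 112 (2004).

[K1] N. V. Krylov, *An analytic approach to SPDEs*, in Stochastic Partial Differential Equations: Six Perspectives, AMS, 1999.

[K2] N. V. Krylov, *On divergence form SPDEs with VMO coefficients*, SIAM J. Math. Anal. 40 (2009).

[K3] N. V. Krylov, *A relatively short proof of Itô's formula for SPDEs and its applications*, Stoch. PDE Anal. Comput. 1 (2013).

[KL] N. V. Krylov, S. V. Lototsky, *A Sobolev space theory of SPDEs with constant coefficients in a half space*, SIAM J. Math. Anal. 31 (1999).

[KR] N. V. Krylov, B. L. Rozovskii, *Stochastic evolution equations*, J. Soviet Math. 16 (1981).

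[L] D. Lamberton, *Équations d'évolution linéaires associées à des semi-groupes de contractions dans les espaces $L^p$*, J. Funct. Anal. 72 (1987).

[MM] Y. Maekawa, H. Miura, *On isomorphism for the space of solenoidal vector fields and its application to the Stokes problem*, Hokkaido Univ. Preprint Series in Mathematics 1076 (2015).

[MR] R. Mikulevicius, B. L. Rozovskii, *Stochastic Navier–Stokes equations for turbulent flows*, SIAM J. Math. Anal. 35 (2004).

[PS] J. Prüss, R. Schnaubelt, *Solvability and maximal regularity of parabolic evolution equations with coefficients continuous in time*, J. Math. Anal. Appl. 256 (2001).

[T1] M. E. Taylor, *Partial Differential Equations II, III*, Springer, 1996.

[T2] M. E. Taylor, *Pseudodifferential Operators and Nonlinear PDE*, Birkhäuser, 1991.

[U] S. Ukai, *A solution formula for the Stokes equation in $\mathbb R^n_+$*, Comm. Pure Appl. Math. 40 (1987).

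[Z] M. Zhao, *Delayed blow-up by transport noise for the 3D Navier–Stokes equation with Navier-slip boundary conditions*, arXiv:2606.19060.
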